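\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\emb}{\hookrightarrow}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\title[Discontinuous homomorphisms from $C^*$-algebras]{Range decreasing states and the Albrecht--Dales conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Albrecht and Dales conjectured in 1983 that every homomorphism from a $C^*$-algebra into a Banach algebra is continuous, provided that the $C^*$-algebra has only finitely many inequivalent irreducible representations of each finite dimension. We show that the conjecture is false under the continuum hypothesis, and hence independent of ZFC. One counterexample is simple, separable and nuclear. Another has continuous trace and no finite dimensional irreducible representation. In the positive direction, we prove the conjecture in ZFC for all $C^*$-algebras of real rank zero, which includes the known cases of $AW^*$-algebras and AF algebras. The proofs have parallels with the method of range decreasing homomorphisms and their support points.
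\end{abstract}

\maketitle


\section{Introduction \label{intro}}

All algebras below are over $\bc$. A homomorphism is a linear multiplicative map; it need not be continuous or preserve an involution. Ideals are two-sided and need not be closed. An irreducible representation of a $C^*$-algebra is a nonzero irreducible $*$-representation on a Hilbert space. We work in ZFC, and we mark every use of the continuum hypothesis by (CH). We say that a $C^*$-algebra has property (F) if, for each $n \in \bn$, it has only finitely many equivalence classes of irreducible representations of dimension $n$.

The continuity of homomorphisms from commutative $C^*$-algebras is well understood. Bade and Curtis \cite{bc} showed that the discontinuity of a homomorphism from $C(X)$ into a Banach algebra is concentrated at finitely many points of the compact space $X$. Under CH, Dales \cite{d79} and Esterle \cite{e78} constructed discontinuous homomorphisms from $C(X)$ for every infinite $X$. Solovay and Woodin showed that this cannot be done in ZFC alone \cite{dw}.

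Noncommutativity tends to force continuity. Johnson \cite{j} proved that all homomorphisms from the algebra of bounded operators on a Hilbert space are continuous. By a theorem of Sinclair \cite{s}, the same is true for every unital $C^*$-algebra without finite dimensional irreducible representations. In the opposite direction, Albrecht and Dales \cite{ad} proved under CH that a $C^*$-algebra without property (F) admits a discontinuous homomorphism into a Banach algebra. They conjectured that there is no other source of discontinuity:

\vspace{2mm}

\noindent (AD) {\it Every homomorphism from a $C^*$-algebra with property (F) into a Banach algebra is continuous.}

\vspace{2mm}

\noindent They verified (AD) for a class that contains the $AW^*$-algebras. Ermert \cite{er} verified it for AF algebras and some other inductive limits. An account of the problem is given in \cite[Section 5.4]{d}. As far as we know, it has remained open, even for simple algebras.

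We settle the conjecture. We construct in ZFC two separable nuclear $C^*$-algebras that have no finite dimensional irreducible representation, and yet have a nonzero homomorphism into a field (Theorem \ref{examples}). The first algebra is simple, and the second has continuous trace. Under CH, each of them has a discontinuous homomorphism into a commutative radical Banach algebra. Both examples rest on the topology of vector bundles. We complement them by proving (AD) in ZFC for every $C^*$-algebra of real rank zero (Theorem \ref{rr0}). We do not obtain a necessary and sufficient condition for automatic continuity that is valid for all $C^*$-algebras.

These theorems have the following consequences.

Application 1: The statement (AD) is independent of ZFC, and so is its restriction to simple separable nuclear algebras (Corollary \ref{independent}).

Application 2: Under CH, a simple separable $C^*$-algebra can carry an incomplete algebra norm. In ZFC, its commutators can generate a proper ideal (Corollary \ref{norm}).

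Application 3: Under CH, a $C^*$-algebra of real rank zero admits a discontinuous homomorphism into a Banach algebra if and only if it fails to have property (F) (Corollary \ref{iff}).

Our arguments have parallels with the method of N. Zhang \cite{z}. A homomorphism defined on a space of maps is called range decreasing if its value at each map lies in the range of that map. Zhang attaches a set of support points to a homomorphism, and limits the size of this set by testing the homomorphism on elements with disjoint supports. In this way range decreasing homomorphisms are identified with evaluations \cite[Section 3]{z}. For homomorphisms between algebras of sections, the number of support points is bounded by the dimension of the fiber \cite[Theorem 12.1]{z}.

The resemblance appears in two places. For the counterexamples we build a homomorphism out of evaluations. If a line in one fiber of a vector bundle is invariant under a self-adjoint endomorphism $a$, then evaluation on this line sends $a$ to a point of its spectrum, and it is multiplicative on products involving $a$. No line is invariant under all endomorphisms. However, an Euler class forces every finite set of them to have a common invariant line. An ultrafilter then gives a homomorphism that behaves like the evaluation at a point at infinity. For the positive result we reduce the support of a discontinuity to a single point, and we then bound the multiplicity of the algebra at this point.

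Several ingredients come from elsewhere. The bundles of Section \ref{lines} are variants of those of Dixmier and Douady \cite{dd}, and the simple inductive limit follows Villadsen \cite{v}. The work closest to our construction is that of Robert and R{\o}rdam \cite{rr}, who used Euler classes to find simple infinite dimensional unital $C^*$-algebras whose product has a character. That character vanishes on the direct sum. Here we need functionals that are exactly multiplicative before any limit is taken, so that they still detect elements vanishing at infinity. Ideals generated algebraically by commutators are studied in \cite{gt}. The passage from an integral domain to a Banach algebra is a theorem of Esterle \cite{e79}.

The sections are arranged as follows. Section \ref{pre} collects the results that we quote, together with some facts on Hilbert modules. In Section \ref{states} we construct homomorphisms from families of states. Section \ref{lines} contains the topological argument, and Section \ref{counter} contains the counterexamples. In Section \ref{support} we study the support of a discontinuous homomorphism. In Section \ref{realrank} we prove (AD) for algebras of real rank zero.


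\section{Preliminaries \label{pre}}

We quote two results that involve set theory. The first is due to Esterle \cite{e79}; see also \cite[Section 5.7]{d}.

\begin{thm}[CH] \label{esterle}
Every commutative complex algebra of cardinality $2^{\aleph_0}$ that is an integral domain without identity is isomorphic to a subalgebra of a commutative radical Banach algebra.
\end{thm}

\begin{thm} \label{woodin}
If ZFC is consistent, then it is consistent with ZFC that every homomorphism from a $C^*$-algebra into a Banach algebra is continuous.
\end{thm}

For commutative $C^*$-algebras, Theorem \ref{woodin} is the theorem of Solovay and Woodin \cite{dw}. The general case follows from a theorem of Cuntz \cite{c}: a seminorm on a $C^*$-algebra is continuous if it is continuous on each commutative $C^*$-subalgebra.

The rest of this section is needed only in Sections \ref{support} and \ref{realrank}. Let $A$ be a $C^*$-algebra. For $a \in A$, we regard $H_a=\overline{aA}$ as a Hilbert $A$-module with $\langle x, y \rangle=x^*y$. Note that $a \in H_a=H_{aa^*}$. For Hilbert $A$-modules $F$ and $G$, we write $F \emb G$ if there is a linear map $F \to G$ that preserves inner products. Such a map is automatically $A$-linear, but it need not have an adjoint. We have
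\begin{equation} \label{modules}
H_{a^*} \cong H_a, \qquad H_{a+b} \emb H_a \oplus H_b, \qquad a, b \in A.
\end{equation}
The first relation comes from the polar decomposition of $a$. For the second, put $c=aa^*+bb^*$. Then $a+b \in H_c$, and
$c^{1/2}y \mapsto ((aa^*)^{1/2}y, (bb^*)^{1/2}y)$
extends to an embedding of $H_c$ in $H_a \oplus H_b$.

The space $H_a$ is a nondegenerate left module over the hereditary subalgebra $\overline{aAa^*} \subset H_a$. By the Cohen--Hewitt factorization theorem \cite[Section 2.9]{d}, every sequence $x_j \to 0$ in $H_a$ can be written as
\begin{equation} \label{cohen}
x_j=yx'_j, \quad \text{where } y \in \overline{aAa^*} \text{ and } x'_j \to 0 \text{ in } H_a.
\end{equation}

We call an ideal $Z$ of $A$ a $z$-ideal if $H_a \subset Z$ for each $a \in Z$. For $A=C(X)$ with $X$ compact, this is the usual notion. Every closed ideal is a $z$-ideal. A Hilbert $A$-module $F$ is said to be $Z$-null if $\langle x, x \rangle \in Z$ for all $x \in F$. Submodules and finite direct sums of $Z$-null modules are $Z$-null.

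\begin{prop} \label{zideal}
\begin{itemize}
\item[(a)] Let $Z$ be a $z$-ideal and $a \in A$. Then $H_a$ is $Z$-null if and only if $a \in Z$.

\item[(b)] The smallest $z$-ideal containing a nonempty set $\cs \subset A$ consists of those $a \in A$ for which
$H_a \emb H_{b_1} \oplus \cdots \oplus H_{b_m}$ for some $b_1, \dots, b_m \in \cs$.
\end{itemize}
\end{prop}
\begin{proof}
(a) If $a \in Z$, then $H_a \subset Z$, so $H_a$ is $Z$-null. If $H_a$ is $Z$-null, then $a^*a \in Z$, so $a^* \in H_{a^*a} \subset Z$. These two implications show that $Z$ is self-adjoint, and (a) follows.

(b) The set described contains $\cs$, and it contains $H_a$ whenever it contains $a$. By (\ref{modules}), it is closed under adjoints and sums. Hence it is a $z$-ideal. By (a), it lies in every $z$-ideal that contains $\cs$.
\end{proof}

Let $k \in \bn$. We say that a positive element $c \in A$ is $k$-fold if there are $x_1, \dots, x_k \in A$ with $x_i^*x_j=\delta_{ij}c$. This is equivalent to $H_c^{\oplus k} \emb A$. In particular, all positive elements of $\overline{cAc}$ are then $k$-fold. Let $I_k(A)$ be the closed ideal generated by the $k$-fold elements.

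A representation of dimension less than $k$ vanishes on $I_k(A)$, by a comparison of ranks. An irreducible representation of dimension at least $k$ does not vanish on $I_k(A)$. This is Glimm's lemma, a consequence of Kadison's transitivity theorem and the projectivity of $C_0((0,1], M_k)$ \cite{l}. Thus $I_k(A)$ is the common kernel of the irreducible representations of dimension less than $k$, and
\begin{equation} \label{propf}
A \text{ has property (F)} \iff \dim A/I_k(A)<\infty \text{ for all } k \in \bn.
\end{equation}

A $C^*$-algebra $A$ has real rank zero if its self-adjoint elements with finite spectrum are dense among all self-adjoint elements. In this case every hereditary subalgebra has real rank zero, and every separable hereditary subalgebra has an increasing sequence of projections as an approximate unit \cite{bp}.

Let $V(A)$ be the monoid of Murray--von Neumann classes $[p]$ of projections in matrix algebras over $A$. We write $x \le y$ if $x+x'=y$ for some $x'$. If $A$ has real rank zero, then $V(A)$ has the refinement property \cite{sz, ap}: whenever $\sum_i x_i=\sum_j y_j$ with finite sums, there are $z_{ij}$ such that $x_i=\sum_j z_{ij}$ and $y_j=\sum_i z_{ij}$. In particular, if $x \le y_1+y_2$, then $x=x_1+x_2$ with $x_i \le y_i$. We also use the following consequence of refinement \cite[Lemma 1.9]{w}. If $u+v=ny$, then there are $y_0, \dots, y_n$ such that
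\begin{equation} \label{wehrung}
y=\sum_{j=0}^n y_j, \qquad u=\sum_{j=0}^n jy_j, \qquad v=\sum_{j=0}^n (n-j)y_j.
\end{equation}


\section{Homomorphisms defined by range decreasing states \label{states}}

Following Kadison and Singer \cite{ks}, we say that a state $\omega$ of a $C^*$-algebra $A$ is definite on a self-adjoint element $a$ if $\omega(a^2)=\omega(a)^2$. Extend $\omega$ to the unitization, and apply the Cauchy--Schwarz inequality to $a-\omega(a)1$. This gives
\begin{equation} \label{definite}
\omega(ab)=\omega(a)\omega(b), \qquad b \in A.
\end{equation}
Hence $\omega$ restricts to an evaluation on the unital algebra generated by $a$. In particular, it is range decreasing on this algebra of continuous functions. The next theorem assembles such states into a homomorphism on the whole of $A$.

\begin{thm} \label{glue}
Let $A$ be a separable $C^*$-algebra without characters, $A_0$ a dense $*$-subalgebra, and $p_1, p_2, \dots$ projections in $A$. Suppose that for every $k \in \bn$ and all self-adjoint $a_1, \dots, a_k \in A_0$, there is a state $\omega$ of $A$ that is definite on $a_1, \dots, a_k$ and satisfies $\omega(p_k)=1$. Then the following statements hold.
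\begin{itemize}
\item[(a)] There is a nonzero homomorphism from $A$ into a field extension of $\bc$.

\item[(b)] {\rm (CH)} There is a discontinuous homomorphism from $A$ into a commutative radical Banach algebra.
\end{itemize}
\end{thm}
\begin{proof}
(a) First we show that the hypothesis holds for all self-adjoint $a_1, \dots, a_k \in A$. The set
$$S_k=\{\omega \in A^*: \omega \ge 0, \ \|\omega\| \le 1, \ \omega(p_k)=1\}$$
is weak$^*$ compact and consists of states. The function
$\omega \mapsto \sum_{l=1}^k (\omega(a_l^2)-\omega(a_l)^2)$
is continuous and nonnegative on $S_k$. Its minimum depends continuously on $(a_1, \dots, a_k)$, and it is zero on a dense set of tuples. So the minimum is always zero.

Let $\Lambda$ be the set of nonempty finite sets of self-adjoint elements of $A$. For each $F \in \Lambda$, choose a state $\omega_F \in S_{|F|}$ that is definite on every element of $F$. The sets $\{F \in \Lambda: F \supset F_0\}$, $F_0 \in \Lambda$, have the finite intersection property, so they belong to an ultrafilter $\cu$ on $\Lambda$. Let $K$ be the quotient of the algebra of all functions $\Lambda \to \bc$ by the ideal of functions that vanish on a member of $\cu$. Then $K$ is a field containing $\bc$. Define a linear map
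$$\chi: A \to K, \qquad \chi(a)=\text{the class of } (\omega_F(a))_{F \in \Lambda}.$$

Let $a, b \in A$ with $a$ self-adjoint. By (\ref{definite}), we have $\omega_F(ab)=\omega_F(a)\omega_F(b)$ whenever $a \in F$. Thus $\chi(ab)=\chi(a)\chi(b)$, and by linearity $\chi$ is a homomorphism. Put $h=\sum_k 2^{-k}p_k$. Then $\omega_F(h) \ge 2^{-|F|}>0$ for every $F$. Hence $\chi(h) \ne 0$.

(b) The algebra $\chi(A)$ is an integral domain. It has cardinality $2^{\aleph_0}$, because $A$ is separable and $\chi \ne 0$. We claim that it has no identity. An identity would be a nonzero idempotent of $K$, so we would have $\chi(a)=1$ for some $a \in A$. Then the multiplicative linear functional $b \mapsto \lim_{\cu} \omega_F(b)$ would take the value $1$ at $a$. This is impossible, since $A$ has no characters.

By Theorem \ref{esterle}, there is an injective homomorphism $\iota$ from $\chi(A)$ into a commutative radical Banach algebra. Put $\theta=\iota \circ \chi$. If $\theta$ were continuous, then $A/\ker \theta$ would be a nonzero commutative $C^*$-algebra, and $A$ would have a character. So $\theta$ is discontinuous.
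\end{proof}

In this proof $\lim_{\cu} \omega_F=0$ in the weak$^*$ topology. Thus all values of $\chi$ are infinitesimal. It is essential that (\ref{definite}) holds exactly, since even an error tending to zero could be larger than these values.


\section{Invariant lines in vector bundles \label{lines}}

Fix integers $d_1, d_2, \dots \ge 0$, and put
$$r_j=\sum_{l=1}^j (d_l+1), \qquad m_j=jr_j, \qquad X_i=\prod_{j=1}^i \bc\bp^{m_j}.$$
For $j \le i$, let $\lambda_j$ be the Hermitian line bundle on $X_i$ obtained by pulling back the hyperplane bundle from the $j$-th factor. Put $L_j=\lambda_j \otimes \lambda_j$. The orthogonal sum
\begin{equation} \label{bundle}
E_i=\bigoplus_{j=1}^i \left(L_j \oplus \lambda_j^{\oplus d_j}\right)
\end{equation}
is a Hermitian vector bundle of rank $r_i$ on $X_i$. Let $A_i$ be the $C^*$-algebra of continuous sections of the algebra bundle $\End(E_i)$. The purpose of this section is to prove the following

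\begin{thm} \label{line}
Let $1 \le k \le i$ and $a_1, \dots, a_k \in A_i$. Then there is a point $t \in X_i$ such that the fiber $(L_k)_t$ is invariant under $a_1(t), \dots, a_k(t)$.
\end{thm}
\begin{proof}
Let $q \in A_i$ be the projection onto the summand $L_k$ of (\ref{bundle}), and let $L_k^{\perp}$ be the sum of the other summands. The tuple
$$s=((1-q)a_1q, \dots, (1-q)a_kq)$$
is a continuous section of $W=\Hom(L_k, L_k^{\perp})^{\oplus k}$. We have to show that $s$ has a zero. If $L_k^{\perp}=0$, there is nothing to prove. Otherwise it suffices to show that the Euler class of $W$ is nonzero.

Put $z_j=c_1(\lambda_j)$. Then
$$H^*(X_i; \bz)=\bz[z_1, \dots, z_i]/(z_1^{m_1+1}, \dots, z_i^{m_i+1}).$$
The bundle $W$ is a sum of line bundles, so its Euler class is the product of their first Chern classes. It is represented by the polynomial
$$e=(-z_k)^{kd_k} \prod_{j \ne k} (2z_j-2z_k)^k (z_j-2z_k)^{kd_j}.$$
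Order the monomials lexicographically with $z_i>\cdots>z_1$. The leading monomial of a product is the product of the leading monomials. Each linear factor with $j>k$ contributes $z_j$, and every other linear factor contributes $z_k$. Hence the monomial
$$z_k^{k(r_k-1)} \prod_{j=k+1}^i z_j^{k(d_j+1)}$$
occurs in $e$ with a nonzero integer coefficient. We have $k(r_k-1) \le m_k$, and $k(d_j+1) \le jr_j=m_j$ for $j>k$. The monomials $\prod_j z_j^{n_j}$ with $n_j \le m_j$ form a basis of $H^*(X_i; \bz)$, and all other monomials are zero in this ring. Therefore the class of $e$ is nonzero.
\end{proof}

The number of sections in Theorem \ref{line} is tied to the choice of the line. If $E_i$ has rank at least $2$, then no line is invariant under all of $A_i$.


\section{The counterexamples \label{counter}}

\begin{thm} \label{examples}
There exist separable nuclear $C^*$-algebras $A^{\mathrm{s}}$ and $A^{\mathrm{c}}$ with the following properties.
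\begin{itemize}
\item[(a)] The algebra $A^{\mathrm{s}}$ is simple. The algebra $A^{\mathrm{c}}$ has continuous trace and compact metrizable spectrum.

\item[(b)] All irreducible representations of $A^{\mathrm{s}}$ and $A^{\mathrm{c}}$ are infinite dimensional. In particular, both algebras have property (F).

\item[(c)] Each of the two algebras has a nonzero homomorphism into a field extension of $\bc$.

\item[(d)] {\rm (CH)} Each of the two algebras has a discontinuous homomorphism into a commutative radical Banach algebra.
\end{itemize}
\end{thm}
\begin{proof}
We use the notation of Section \ref{lines}. Let $X=\prod_{j=1}^{\infty} \bc\bp^{m_j}$, and let $\pi_i: X_{i+1} \to X_i$ be the projection. Note that
\begin{equation} \label{next}
E_{i+1}=\pi_i^*E_i \oplus \lambda_{i+1}^{\oplus d_{i+1}} \oplus L_{i+1}.
\end{equation}
Both algebras will be inductive limits of the $A_i$ under injective $*$-homomorphisms $\varphi_i: A_i \to A_{i+1}$. Such a limit is separable and nuclear.

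For $A^{\mathrm{c}}$, we take $d_j=0$ for all $j$, and we put $\varphi_i(a)=\pi_i^*a \oplus 0$.

For $A^{\mathrm{s}}$, we take $d_j=2^{j-1}-1$. Then $r_j=2^j-1$, so $d_{i+1}=r_i$. Choose a sequence $(y_i)$ in $X$ all of whose tails are dense, and let $x_i \in X_i$ be the projection of $y_i$. Identify the middle summand of (\ref{next}) with $(E_i)_{x_i} \otimes \lambda_{i+1}$, and put
$$\varphi_i(a)=\pi_i^*a \oplus (a(x_i) \otimes 1) \oplus 0.$$

In either case, let $A$ denote the limit. We regard the $A_i$ as subalgebras of $A$. Let $p_k \in A_k$ be the projection onto $L_k$.

(a) Recall that a nowhere vanishing section generates $A_i$ as a closed ideal. In $A^{\mathrm{c}}$, the image of $p_1$ in each $A_i$ is the projection onto $L_1$. Hence $p_1$ is full, and $p_1A^{\mathrm{c}}p_1$ is the limit of the algebras $C(X_i)$, which is $C(X)$. So $A^{\mathrm{c}}$ is Morita equivalent to $C(X)$. It follows that $A^{\mathrm{c}}$ has continuous trace and spectrum $X$.

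Let $J$ be a nonzero closed ideal of $A^{\mathrm{s}}$. Then $J$ contains a nonzero element $a$ of some $A_j$. For $i \ge j$, the image of $a$ in $A_i$ has the pullback of $a$ as a direct summand. By the choice of $(y_i)$, this image is nonzero at $x_i$ for some $i \ge j$. Then the image of $a$ in $A_l$ vanishes nowhere, for every $l>i$. Thus $J$ contains $A_l$ for all $l>i$, and $J=A^{\mathrm{s}}$.

(b) A nonzero representation of $A$ is nonzero on $A_i$ for all large $i$. Every irreducible representation of $A_i$ has dimension $r_i$, and $r_i \to \infty$. This proves (b). In particular, $A$ has no characters.

(c), (d) We verify the hypothesis of Theorem \ref{glue} with $A_0=\bigcup_i A_i$. Let $a_1, \dots, a_k \in A_0$ be self-adjoint, and choose $i \ge k$ such that they lie in $A_i$. Let $t \in X_i$ be given by Theorem \ref{line}, and let $\xi \in (L_k)_t$ be a unit vector. Define a state of $A_i$ by
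$$\omega(a)=\langle a(t)\xi, \xi \rangle, \qquad a \in A_i.$$
Since $\xi$ is an eigenvector of each $a_l(t)$, the state $\omega$ is definite on $a_1, \dots, a_k$. By the definition of the connecting maps, the image of $p_k$ in $A_i$ dominates the projection onto the summand $L_k$ of $E_i$. Hence $\omega(p_k)=1$. Any extension of $\omega$ to a state of $A$ has the required properties.
\end{proof}

By Sinclair's theorem quoted in Section \ref{intro}, an algebra satisfying (b) and (d) cannot be unital. The unitizations of $A^{\mathrm{s}}$ and $A^{\mathrm{c}}$ are unital counterexamples to (AD) under CH, each with exactly one finite dimensional irreducible representation.

\begin{cor} \label{independent}
If ZFC is consistent, then (AD) can be neither proved nor refuted in ZFC. The same holds for the restriction of (AD) to simple separable nuclear algebras, and for its restriction to separable algebras with continuous trace.
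\end{cor}
\begin{proof}
By Theorem \ref{examples}, all three statements fail under CH. By Theorem \ref{woodin}, all three are consistent with ZFC.
\end{proof}

\begin{cor} \label{norm}
The commutators of the simple $C^*$-algebra $A^{\mathrm{s}}$ generate a proper ideal. Under CH, there is an incomplete algebra norm on $A^{\mathrm{s}}$.
\end{cor}
\begin{proof}
The commutators lie in the kernel of the homomorphism of Theorem \ref{examples}(c). If $\theta$ is the homomorphism of Theorem \ref{examples}(d), then $\|a\|+\|\theta(a)\|$ is an algebra norm that dominates the $C^*$-norm and is not equivalent to it. By the open mapping theorem, this norm is incomplete.
\end{proof}


\section{Support points of a discontinuous homomorphism \label{support}}

Let $Z$ be a $z$-ideal of a $C^*$-algebra $A$. We call a positive element $b \in A \setminus Z$ a support point modulo $Z$ if $H_b$ does not contain two orthogonal submodules neither of which is $Z$-null. Thus a support point cannot be split into two nonnegligible parts with disjoint supports. In this section we show that a discontinuous homomorphism leads to a support point, finitely many copies of which control an ideal of finite codimension.

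\begin{thm} \label{point}
Let $A$ be a separable $C^*$-algebra that admits a discontinuous homomorphism into a Banach algebra. Then there exist a closed ideal $M$ of finite codimension in $A$, a $z$-ideal $Z$ of $A$ that is a proper dense subspace of $M$, and a support point $b$ modulo $Z$ such that
\begin{equation} \label{finiterank}
M \emb H_b^{\oplus n} \oplus H_{z_1} \oplus \cdots \oplus H_{z_m}
\end{equation}
for some $n \in \bn$ and $z_1, \dots, z_m \in Z$.
\end{thm}

Parts (b) and (c) of the next lemma are versions of arguments of Bade and Curtis \cite{bc} and Sinclair \cite{s}.

\begin{lemma} \label{null}
Let $\theta$ be a homomorphism from a $C^*$-algebra $A$ into a Banach algebra, and put
$\cn=\{a \in A: \theta \text{ is continuous on } H_a\}$.
\begin{itemize}
\item[(a)] The set $\cn$ is a $z$-ideal.

\item[(b)] There is no infinite sequence of pairwise orthogonal positive elements in $A \setminus \cn$.

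\item[(c)] The closure of $\cn$ has finite codimension in $A$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose that $T=(T_1, \dots, T_m)$ embeds $H_a$ in $H_{b_1} \oplus \cdots \oplus H_{b_m}$, where $b_1, \dots, b_m \in \cn$. By Proposition \ref{zideal}(b), it is enough to show that $a \in \cn$. Let $x_j \to 0$ in $H_a$, and write $x_j=yx'_j$ as in (\ref{cohen}). Since $y^* \in H_a$, we have
$$x_j=\langle y^*, x'_j \rangle=\sum_{l=1}^m (T_ly^*)^* (T_lx'_j).$$
For each $l$, the sequence $T_lx'_j$ tends to zero in $H_{b_l}$, so $\theta(T_lx'_j) \to 0$. Hence $\theta(x_j) \to 0$.

(b) Assume that $(a_j)$ is such a sequence. By (\ref{cohen}), for each $j$ there is $y_j \in \overline{a_jAa_j}$ such that $x \mapsto \theta(y_jx)$ is unbounded on the unit ball of $H_{a_j}$. Choose $x_j \in H_{a_j}$ with
$$\|x_j\| \le 2^{-j}, \qquad \|\theta(y_jx_j)\|>j\|\theta(y_j)\|,$$
and put $x=\sum_j x_j$. By orthogonality, $y_jx=y_jx_j$. Thus $\|\theta(x)\|>j$ for every $j$, which is absurd.

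(c) If $A/\overline{\cn}$ is infinite dimensional, then it contains a self-adjoint element with infinite spectrum $\Sigma$. Lift this element to a self-adjoint $a \in A$. Choose nonnegative continuous functions $f_j$ on the real line, with pairwise disjoint supports, such that $f_j(0)=0$ and $f_j|_{\Sigma} \ne 0$. The elements $f_j(a)$ contradict (b).
\end{proof}

\noindent {\it Proof of Theorem \ref{point}.}
Let $\theta$ be a discontinuous homomorphism, and let $\cn$ be as in Lemma \ref{null}. The closed ideal $M=\overline{\cn}$ has finite codimension, so $\theta$ is discontinuous on $M$. Let $h$ be a strictly positive element of $M$. Then $H_h=M$, and hence $h \notin \cn$. The union of a chain of $z$-ideals is a $z$-ideal. By Zorn's lemma, there is a $z$-ideal $Z$ of $A$ that is maximal subject to $\cn \subset Z \subset M$ and $h \notin Z$. It is a proper dense subspace of $M$.

Suppose that $M$ contains no support point modulo $Z$. Put $b_0=h$. Given a positive element $b_{j-1} \in M \setminus Z$, we can find $x, y \in H_{b_{j-1}} \setminus Z$ with $x^*y=0$. Put $c_j=xx^*$ and $b_j=yy^*$. These elements lie outside $Z$, because $x \in H_{c_j}$ and $y \in H_{b_j}$. We have $c_jH_{b_j}=0$, and $c_l \in H_{b_j}$ for $l>j$. So the $c_j$ are pairwise orthogonal, contrary to Lemma \ref{null}(b).

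Thus there is a support point $b \in M$. The $z$-ideal generated by $Z$ and $b$ lies in $M$ and is larger than $Z$. By maximality, it contains $h$. Proposition \ref{zideal}(b) now gives (\ref{finiterank}). \qed


\section{Algebras of real rank zero \label{realrank}}

\begin{thm} \label{rr0}
Let $A$ be a $C^*$-algebra of real rank zero with property (F). Then every homomorphism from $A$ into a Banach algebra is continuous.
\end{thm}

All $AW^*$-algebras and all AF algebras have real rank zero, so Theorem \ref{rr0} covers both of these cases from \cite{ad, er}. Its proof requires three lemmas. We call a Hilbert $A$-module diagonal if it is isomorphic to a countable direct sum of modules $pA$, where the $p$ are projections in $A$. If $A$ is separable and has real rank zero, then every $H_a$ is diagonal, since $\overline{aAa^*}$ has an increasing approximate unit of projections.

\begin{lemma} \label{riesz}
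Let $A$ have real rank zero, and let $F_1, \dots, F_k$ and $G_0, \dots, G_n$ be diagonal Hilbert $A$-modules with $\bigoplus_i F_i \emb \bigoplus_l G_l$. Then there are Hilbert $A$-modules $F_{il}$ such that $F_i \cong \bigoplus_l F_{il}$ for each $i$, and $\bigoplus_i F_{il} \emb G_l$ for each $l$.
\end{lemma}
\begin{proof}
List the summands of all the $F_i$ as $q_1A, q_2A, \dots$, and those of all the $G_l$ as $p_1A, p_2A, \dots$. Put $G=\bigoplus_m p_mA$. The image of $q_1A$ in $G$ is the range of a compact projection $Q$ on $G$. Let $\Pi_N$ be the projection onto the first $N$ summands of $G$. The $\Pi_N$ form an approximate unit for the compact operators on $G$. So for large $N$ there is a unitary $U$ on $G$ with $UQU^* \le \Pi_N$. With $y=[\Pi_N-UQU^*] \in V(A)$, we have
$$[q_1]+y=[p_1]+\cdots+[p_N].$$
By refinement, there are projections $s_{1m} \le p_m$, $m \le N$, such that
$$\sum_{m \le N} [s_{1m}]=[q_1], \qquad \sum_{m \le N} [p_m-s_{1m}]=y.$$
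Put $s_{1m}=0$ for $m>N$. Then $(1-Q)G \cong \bigoplus_m (p_m-s_{1m})A$, and $\bigoplus_{j \ge 2} q_jA$ embeds in this module.

Repeating the argument, we obtain projections $s_{jm} \le p_m$. For fixed $m$ they are pairwise orthogonal. For fixed $j$ only finitely many are nonzero, and $q_jA \cong \bigoplus_m s_{jm}A$. Let $F_{il}$ be the direct sum of those $s_{jm}A$ for which $q_jA$ belongs to $F_i$ and $p_mA$ belongs to $G_l$.
\end{proof}

\begin{lemma} \label{rotate}
Let $P_1 \le P_2 \le \cdots$ be an approximate unit of projections in a $C^*$-algebra $B$, and let $G$ be a Hilbert $B$-module. If $P_mB \emb G$ for every $m$, then $B \emb G \oplus G$.
\end{lemma}
\begin{proof}
Let $T_m: P_mB \to G$ be an embedding. It has the adjoint $\xi \mapsto \langle T_mP_m, \xi \rangle$. The operator $S=T_mP_mT_{m+1}^*$ is a partial isometry on $G$, so
$$U_m=\begin{pmatrix} S & 1-SS^* \\ 1-S^*S & S^* \end{pmatrix}$$
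is a unitary on $G \oplus G$. For $x \in P_mB$, we have $U_m(T_{m+1}x, 0)=(T_mx, 0)$. Hence the embeddings
$$P_mB \ni x \mapsto U_1 \cdots U_{m-1}(T_mx, 0) \in G \oplus G$$
extend one another. They define an embedding of $B=\overline{\bigcup_m P_mB}$.
\end{proof}

The next lemma is a nonunital counterpart of the divisibility results of Perera and R{\o}rdam \cite{pr}.

\begin{lemma} \label{divide}
Let $B$ be a separable $C^*$-algebra of real rank zero with no irreducible representation of dimension less than $k$. Then there is a diagonal Hilbert $B$-module $F$ such that
$F^{\oplus k} \emb B \emb F^{\oplus 4k}$.
\end{lemma}
\begin{proof}
Let $P_1 \le P_2 \le \cdots$ be an approximate unit of projections in $B$. We claim the following. If $f \le P_m$ is a projection with $[f]=kz$, then there are $m'>m$ and $z' \in V(B)$ such that
\begin{equation} \label{step}
kz' \le [P_{m'}-f], \qquad [P_m] \le 2k(z+z').
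\end{equation}

We have $B=I_k(B)$. A $k$-fold element $c$ lies in the closed ideal generated by the projections of $\overline{cBc}$, and these are $k$-fold. So $B$ is generated as a closed ideal by its $k$-fold projections. It follows that
$[P_m] \le [e_1]+\cdots+[e_s]$
for some $k$-fold projections $e_1, \dots, e_s$. Each $k[e_l]$ is the class of a projection in $B$. Thus we can choose $m'>m$ with $k[e_l] \le [P_{m'}]$ for all $l$.

Consider decompositions $[P_{m'}]=k\zeta+\eta$, beginning with $\zeta=z$ and $\eta=[P_{m'}-f]$. If $\eta=k\delta+\eta'$, then we may replace $(\zeta, \eta)$ by $(\zeta+\delta, \eta')$. We call this a move by $\delta$. After any number of moves, we have $\zeta=z+z'$ with $kz' \le [P_{m'}-f]$.

Let $y=[e_l]$. Since $ky \le k\zeta+\eta$, we can write $ky=u+v$ with $u \le \eta$ and $v \le k\zeta$. By (\ref{wehrung}), we have $y=y_0+\cdots+y_k$, where
$$ky_k \le u \le \eta, \qquad y_0+\cdots+y_{k-1} \le v \le k\zeta.$$
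After a move by $y_k$, the new $\zeta$ satisfies $y \le k\zeta$. We do this for $l=1, \dots, s$ in turn. At the end, $[P_m] \le sk\zeta$.

Next, since $[P_m] \le k\zeta+\eta$, we can write $[P_m]=u'+u$ with $u' \le k\zeta$ and $u \le \eta$. As $u \le sk\zeta$, another application of (\ref{wehrung}) gives $\zeta=\sum_j \zeta_j$ and $u=\sum_j j\zeta_j$. Put $\delta=\sum_j \lfloor j/k \rfloor \zeta_j$. Then
$$k\delta \le u \le \eta, \qquad u \le k\delta+(k-1)\zeta.$$
Hence a move by $\delta$ is possible, and $[P_m] \le 2k(\zeta+\delta)$. This proves (\ref{step}).

Starting with $m_1=1$ and $f_1=0$, we apply (\ref{step}) repeatedly. We obtain integers $m_1<m_2<\cdots$, projections $f_1 \le f_2 \le \cdots$ with $f_j \le P_{m_j}$, and projections $g_j \in B$ such that
$$[f_{j+1}-f_j]=k[g_j], \qquad [P_{m_j}] \le 2k([g_1]+\cdots+[g_j]).$$
Put $F=\bigoplus_j g_jB$. The first relation gives $F^{\oplus k} \emb B$. The second gives $P_mB \emb F^{\oplus 2k}$ for all $m$. By Lemma \ref{rotate}, we have $B \emb F^{\oplus 4k}$.
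\end{proof}

\noindent {\it Proof of Theorem \ref{rr0}.}
Suppose that $\theta$ is a discontinuous homomorphism from $A$ into a Banach algebra.

First assume that $A$ is separable. Let $M$, $Z$, $b$, $n$ and $z_1, \dots, z_m$ be as in Theorem \ref{point}. Put $k=n+1$ and $B=M \cap I_k(A)$. By (\ref{propf}), the closed ideal $B$ has finite codimension in $M$. If $B \subset Z$, then $Z/B$ is a dense subspace of the finite dimensional space $M/B$, and so $Z=M$. This is false. Hence $B \not\subset Z$, and the module $B$ is not $Z$-null.

An irreducible representation of $B$ extends to an irreducible representation of $A$ on the same space, and the extension does not vanish on $I_k(A)$. So $B$ has no irreducible representation of dimension less than $k$. Let $F$ be given by Lemma \ref{divide}. Since $B$ is an ideal, $F$ is also a diagonal Hilbert $A$-module. It is not $Z$-null, because $B \emb F^{\oplus 4k}$. By (\ref{finiterank}),
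$$F^{\oplus k} \emb B \subset M \emb G_0 \oplus G_1 \oplus \cdots \oplus G_n,$$
where $G_0=H_{z_1} \oplus \cdots \oplus H_{z_m}$ is $Z$-null and $G_1=\cdots=G_n=H_b$.

Apply Lemma \ref{riesz} with $F_1=\cdots=F_k=F$. For each $i$, there is an index $l(i)$ such that $F_{il(i)}$ is not $Z$-null. We have $l(i) \ne 0$, since $F_{i0} \emb G_0$. As $k>n$, two of the indices $l(i)$ coincide. Therefore $H_b$ contains two orthogonal submodules that are not $Z$-null. This contradicts the fact that $b$ is a support point.

Now let $A$ be arbitrary. Choose a separable $C^*$-subalgebra $B_1$ on which $\theta$ is discontinuous. Inductively choose separable $C^*$-subalgebras $B_1 \subset B_2 \subset \cdots$ of $A$ with the following two properties:
\begin{itemize}
\item[(i)] each self-adjoint element of $B_j$ is a limit of self-adjoint elements of $B_{j+1}$ with finite spectrum;

\item[(ii)] $B_j \cap I_k(A) \subset I_k(B_{j+1})$ for every $k \in \bn$.
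\end{itemize}
This is possible because it suffices to satisfy (i) and (ii) on countable dense subsets, and each single element requires only countably many further elements of $A$.

Let $A'$ be the closure of $\bigcup_j B_j$. By (i), it has real rank zero. The closed ideal $A' \cap I_k(A)$ of $A'$ is the closure of $\bigcup_j (B_j \cap I_k(A))$. By (ii), it is contained in $I_k(A')$. Hence $A'/I_k(A')$ is a quotient of a subalgebra of $A/I_k(A)$, and it is finite dimensional. By (\ref{propf}), the separable algebra $A'$ has property (F). So $\theta$ is continuous on $A'$, contrary to the choice of $B_1$. \qed

\begin{cor}[CH] \label{iff}
A $C^*$-algebra of real rank zero admits a discontinuous homomorphism into a Banach algebra if and only if, for some $n \in \bn$, it has infinitely many inequivalent irreducible representations of dimension $n$.
\end{cor}
\begin{proof}
Combine Theorem \ref{rr0} with the theorem of Albrecht and Dales quoted in Section \ref{intro}.
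\end{proof}

In particular, Theorem \ref{rr0} shows that all homomorphisms from a simple $C^*$-algebra of real rank zero into a Banach algebra are continuous. By Theorem \ref{examples}, the assumption on the real rank cannot be removed in ZFC, nor can it be replaced by separability and nuclearity.


\end{document}
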